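\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SPH}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The simplex bound for coverings]{The simplex bound for coverings in hyperbolic and spherical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the simplex bound conjectured by Fejes T\'oth and Coxeter for coverings of hyperbolic space by congruent balls or horoballs, in every dimension and for every radius. Balls are represented by vectors in the future cone, as in the Lorentzian construction of Laguerre tessellations. After normalization, the volume of a Delaunay cell that is a simplex is log-concave, and its vertex sectors are log-convex, in the logarithms of the Gram entries. On the sphere we prove the bound for all radii up to $\pi/6$ and for the covering radius of the cross-polytope. As applications, we show that the cross-polytope gives the thinnest covering of $\SPH^d$ by $2d+2$ caps for every $d$, that the $600$-cell gives the thinnest covering of $\SPH^3$ by $120$ caps, and that the least density of a horoball covering of $\HH^3$ is $1.2799\ldots$
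\end{abstract}

\maketitle

\section{Introduction and main results}

A covering by congruent balls is a family of balls of one radius whose union is the whole space. Its density is the average number of balls containing a point. Finding the least density is a classical problem of discrete geometry (see, e.g., \cite{FT64,Bor04,FFK}). The basic lower estimate comes from a local model. Place $d+1$ balls of radius $r$ at the vertices of a regular $d$-simplex of circumradius $r$. The angles of the simplex cut a sector out of each ball. Divide the total volume of these sectors by the volume of the simplex. The \emph{simplex bound} asserts that no covering by balls of radius $r$ has density below this ratio.

The bound is of particular interest in curved spaces, where regular simplices can tile and the bound is then attained. For $d\ge3$ this happens for the simplex and the cross-polytope on $\SPH^d$, the $600$-cell on $\SPH^3$, the ideal honeycomb $\{3,3,6\}$ in $\HH^3$ and the honeycomb $\{3,3,3,5\}$ in $\HH^4$. The first case is classical. In this paper we prove the simplex bound throughout hyperbolic space, and on the sphere for a set of radii that includes the other two spherical cases.

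\subsection{Coverings of Euclidean space}

In $\RR^d$ the simplex bound is a theorem of Coxeter, Few and Rogers \cite{CFR}. They decompose space into Delaunay simplices, which have circumradius at most $r$, and show that the regular simplex minimizes the ratio of the vertex angle sum to the volume. This ratio is a sum of Gaussian integrals and is convex in the squared edge lengths. It can therefore only decrease when the squared edge lengths are averaged over all permutations of the vertices.

\subsection{Coverings of hyperbolic and spherical space}

L.~Fejes T\'oth proved the simplex bounds for packings and coverings of $\SPH^2$ and $\HH^2$ (see \cite{FT64}). The higher-dimensional versions were conjectured by Fejes T\'oth and Coxeter in the 1950s \cite{Cox54,FT59}. The packing bound was proved by Rogers \cite{Rog58} in Euclidean space and by B\"or\"oczky \cite{Bor78} in all spaces of constant curvature. To our knowledge, the covering bound has remained open in $\HH^d$ and $\SPH^d$ for all $d\ge3$. Among its consequences, the optimality of the cross-polytope was known on $\SPH^2$ and on $\SPH^3$ \cite{DLMZ}, and in all dimensions among centrally symmetric configurations \cite{Boro}. The general case was conjectured by B\"or\"oczky Jr.\ and Wintsche \cite{BW}.

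The Euclidean argument does not carry over directly. In a curved space the volume of the simplex contributes a second integral, in the denominator. This integral is also convex in the Gram entries, so averaging them moves it in the wrong direction.

Our starting point is the description of hyperbolic Laguerre tessellations by Gusakova and Spanos \cite{GS}. Put
\[
[x,y]:=x_{d+1}y_{d+1}-\sum_{i=1}^dx_iy_i,\qquad
\cC:=\{x\in\RR^{d+1}:[x,x]\ge0,\ x_{d+1}>0\},
\]
and $\HH^d:=\{u\in\cC:[u,u]=1\}$. In \cite{GS} a weighted point $(v,h)$, with ordinary or ideal nucleus $v$, is encoded by the vector $z=hv\in\cC$, and its power at $u$ is the linear function $[z,u]$. We treat a ball as a sublevel set of this function. For $r\in(0,\infty]$ let
\[
\kappa:=\cosh^{-2}r\in[0,1),\qquad Z_r:=\{z\in\cC:[z,z]=\kappa\},\qquad B(z):=\{u\in\HH^d:[z,u]\le1\}.
\]
The sets $B(z)$, $z\in Z_r$, are exactly the balls of radius $r$ if $r<\infty$, and the horoballs if $r=\infty$. All products $[z,z']$ of non-proportional generators are positive, so we may average their \emph{logarithms}. The main observation of this paper is that in these coordinates the volume integral is log-concave and the sector integrals are log-convex. Averaging then moves both in the desired direction.

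Throughout, $d\ge2$ and $n:=d+1$. For a finite set $F\subset Z_r$ spanning $\RR^n$ and for $z\in F$, define the polytope and the \emph{sector}
\[
Q(F):=\HH^d\cap\pos F,\qquad W(F,z):=B(z)\cap(\pos F+\RR z),
\]
where $\pos$ denotes the positive hull. Thus $W(F,z)$ is the part of $B(z)$ that lies in the angle of $Q(F)$ at the center of $B(z)$. Let $F_r\subset Z_r$ consist of $n$ vectors with pairwise products
\[
g_r:=\frac{n-\kappa}{d}.
\]
Their mean $c$ lies in $\HH^d$ and satisfies $[z,c]=1$ for $z\in F_r$. So $Q(F_r)$ is the regular simplex of circumradius $r$, and all the spheres $\partial B(z)$ pass through its center. The value of the simplex bound is
\[
\vartheta_d(r):=\frac{\sum_{z\in F_r}\Vol W(F_r,z)}{\Vol Q(F_r)}.
\]

\subsection{Main results}

Densities in $\HH^d$ cannot be defined by exhaustion, and we use the invariant setting of Bowen and Radin \cite{BR}. An \emph{invariant random covering} of radius $r$ is a simple point process $\eta$ on $Z_r$ whose law is invariant under orientation-preserving isometries, and such that $\bigcup_{z\in\eta}B(z)=\HH^d$ almost surely. With $o=(0,\ldots,0,1)$, its \emph{density} is
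\[
\vartheta(\eta):=\EE\,\#\{z\in\eta:o\in B(z)\}.
\]
A covering that is invariant under a lattice $\Gamma$ becomes an invariant random covering when moved by a Haar-random isometry modulo $\Gamma$, and $\vartheta(\eta)$ is then its usual density.

\begin{theorem}\label{thm:hyp}
Let $d\ge2$ and $r\in(0,\infty]$. Every invariant random covering $\eta$ of $\HH^d$ of radius $r$ satisfies
\[
\vartheta(\eta)\ge\vartheta_d(r).
\]
If equality holds, then almost surely all Delaunay cells of $\eta$ are congruent to $Q(F_r)$.
\end{theorem}

Let $v_3=1.01494\ldots$ be the volume of the regular ideal tetrahedron.

\begin{corollary}\label{cor:hyp}
Among invariant random coverings, and hence among periodic ones, the following hold.
\begin{enumerate}
\item The least density of a covering of $\HH^3$ by horoballs is $3\sqrt3/(4v_3)=1.2799\ldots$ It is attained by the honeycomb $\{3,3,6\}$.
\item The least density of a covering of $\HH^4$ by balls of radius $r$, where $\cosh r=1+2/\sqrt5$, is $(30+4\sqrt5)/25=1.5577\ldots$ It is attained by the honeycomb $\{3,3,3,5\}$.
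\end{enumerate}
\end{corollary}

We turn to the sphere. Let $\sigma$ be the uniform probability measure on $\SPH^d$. Let $\alpha(T,v)$ be the solid angle of a spherical simplex $T$ at its vertex $v$, with the full angle normalized to $1$. For $r<\pi/2$ let $T_r$ be the regular spherical simplex of circumradius $r$, and put
\[
\nu_d(r):=\frac{\sum_v\alpha(T_r,v)}{\sigma(T_r)},\qquad r_d^\times:=\arccos\frac1{\sqrt{d+1}}.
\]
The simplex bound says that at least $\nu_d(r)$ caps of radius $r$ are needed to cover $\SPH^d$.

\begin{theorem}\label{thm:sph}
Let $d\ge2$, and suppose that $0<r\le\pi/6$ or $r=r_d^\times$. If $N$ closed caps of radius $r$ cover $\SPH^d$, then $N\ge\nu_d(r)$. If equality holds, then the centers are distinct and every facet of their convex hull projects radially onto a copy of $T_r$.
\end{theorem}

\begin{corollary}\label{cor:sph}
\begin{enumerate}
\item For every $d\ge2$, any $2d+2$ points of $\SPH^d$ have covering radius at least $r_d^\times$. Equality holds only for the vertices of a regular cross-polytope.
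\item Any $120$ points of $\SPH^3$ have covering radius at least
\[
\arccos\sqrt{(1+3\cos(\pi/5))/4}=22.23\ldots^\circ.
\]
Equality holds only for the vertices of a regular $600$-cell.
\end{enumerate}
\end{corollary}

By polarity, part (1) implies that a polytope in $\RR^n$ which has at most $2n$ facets and contains the unit ball has a point of norm at least $\sqrt n$. We do not prove the spherical bound for radii $r>\pi/6$ other than $r_d^\times$.

Several ingredients are not ours. The reduction to a single simplex and the averaging over permutations come from \cite{CFR}, and the Gaussian formulas for volumes of simplices are classical. The dual cells of Section~\ref{sec:laguerre} are a variant of the convex hull construction of Epstein and Penner \cite{EP}. The use of Pr\'ekopa's theorem in logarithmic variables is a known device (see, e.g., \cite{Ball}).

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects background on the future cone, invariant coverings and log-concavity. In Section~\ref{sec:laguerre} we construct the Delaunay cells of a covering from its Laguerre tessellation. Theorem~\ref{thm:hyp} and Corollary~\ref{cor:hyp} are proved in Section~\ref{sec:hyp}. Theorem~\ref{thm:sph} and Corollary~\ref{cor:sph} are proved in Section~\ref{sec:sph}.

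\section{Preliminaries}\label{sec:prelim}

\subsection{The future cone}

For $x,y\in\cC$ we have the reverse Cauchy--Schwarz inequality
\begin{equation}\label{eq:rcs}
[x,y]\ge\sqrt{[x,x]\,[y,y]},
\end{equation}
with equality only if $x$ and $y$ are proportional. If $u\in\HH^d$ is at distance $\rho$ from $o$, then $e^\rho u-o\in\cC\cup\{0\}$, and so
\begin{equation}\label{eq:harnack}
[z,o]\le e^\rho[z,u],\qquad z\in\cC.
\end{equation}
In the coordinates $x=tu$, with $t>0$ and $u\in\HH^d$, Lebesgue measure is $t^d\,\dd t\,\Vol(\dd u)$. Hence for Borel sets $E\subset\HH^d$,
\begin{equation}\label{eq:polar}
\Vol E=a\int_{\{tu\,:\,t>0,\,u\in E\}}e^{-[x,x]/2}\,\dd x,\qquad a^{-1}:=\int_0^\infty t^de^{-t^2/2}\,\dd t.
\end{equation}
Since $d\geq 2$, the polytopes $Q(F)$ have finite volume also when their vertices are ideal.

\subsection{Invariant random coverings}

We call $A\subset Z_r$ \emph{locally finite} if $\{z\in A:[z,u]\le b\}$ is finite for all $u\in\HH^d$ and $b>0$. This is condition (P1) of \cite{GS}.

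\begin{lemma}\label{lem:P1}
An invariant random covering of finite density is almost surely locally finite.
\end{lemma}

\begin{proof}
The intensity measure is an invariant measure on the homogeneous space $Z_r$. It is finite on $\{z:[z,o]\le1\}$, which has nonempty interior, so it is a Radon measure. It is therefore a multiple of hyperbolic volume if $r<\infty$. If $r=\infty$, it is a multiple of $t^{d-2}\,\dd t\,\dd\theta$, where $z=t(\theta,1)$. Both measures are finite on $\{z:[z,o]\le b\}$ for every $b$. Now apply \eqref{eq:harnack}.
\end{proof}

We use the mass transport principle (see \cite{BS}) in its simplest form. Let $m\ge0$ be a measurable function on $\HH^d\times\HH^d$ that is invariant under the diagonal action of orientation-preserving isometries. Any two points are exchanged by such an isometry, so $m$ is symmetric and
\begin{equation}\label{eq:mtp}
\int m(o,y)\,\Vol(\dd y)=\int m(x,o)\,\Vol(\dd x).
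\end{equation}

\subsection{Log-concavity and the normal distribution}\label{sec:mills}

Pr\'ekopa's theorem \cite{Pre} states that if $f(x,t)$ is log-concave on $\RR^p\times\RR^q$, then $x\mapsto\int f(x,t)\,\dd t$ is log-concave.

Let $\varphi$ be the standard normal density, $\Psi(t):=\int_t^\infty\varphi$ its tail, and $h:=\varphi/\Psi$ its hazard rate. The function $h$ maps $\RR$ onto $(0,\infty)$ and satisfies $h(t)>t$. By Sampford \cite{Sam},
\begin{equation}\label{eq:sampford}
0<h'<1\qquad\text{and}\qquad h''>0.
\end{equation}
We also have $h'(t)=h(t)(h(t)-t)$ and $(1/\Psi)'=h/\Psi$.

\section{The Laguerre tessellation of a covering}\label{sec:laguerre}

Let $A\subset Z_r$ be locally finite, and suppose that the sets $B(z)$, $z\in A$, cover $\HH^d$. For $c\in\cC$ put
\[
\Phi(c):=\inf_{z\in A}[z,c].
\]
If $c$ is timelike, then the infimum is positive and is attained on a finite set $A(c)$. The Laguerre cell of $z$ in the sense of \cite{GS} is $\{c\in\HH^d:z\in A(c)\}$. We call $c\in\HH^d$ a \emph{vertex} if $A(c)$ spans $\RR^n$, and we call $Q(A(c))$ its \emph{Delaunay cell}. A vertex is determined by the finite set $A(c)$, so there are countably many vertices.

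\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item If $c$ is a vertex, then $c\in B(z)$ for all $z\in A(c)$.
\item The cones $\pos A(c)$ of distinct vertices have disjoint interiors.
\item The Delaunay cells cover $\HH^d$ up to a null set.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:wedges}
Let $F,F'\subset\RR^n$ be finite spanning sets whose positive hulls have disjoint interiors, and let $z\in F\cap F'$. Then $\pos F+\RR z$ and $\pos F'+\RR z$ have disjoint interiors.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cells}]
(1) Since the balls cover, $\Phi\le1$ on $\HH^d$.

(2) For vertices $c\ne c'$, the linear form $x\mapsto[x,c]/\Phi(c)-[x,c']/\Phi(c')$ is nonzero. It is nonpositive on $A(c)$ and nonnegative on $A(c')$.

(3) First we show that $\Phi(c)=0$ for lightlike $c$. Choose a lightlike $c'\in\cC$ with $[c,c']=2$. Then $u_t:=(e^tc+e^{-t}c')/2$ lies in $\HH^d$, and so $\Phi(c)\le2e^{-t}\Phi(u_t)\le2e^{-t}$ for all $t$.

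Now fix $x\in\HH^d$. The function $\Phi$ is upper semicontinuous, so it attains its maximum on the compact set $K:=\{c\in\cC:[x,c]=1\}$. By the above, a maximizer $c$ is timelike. We claim that $x\in\pos A(c)$.

Suppose not. Then there is $w\in\RR^n$ with $[x,w]<0\le[z,w]$ for all $z\in A(c)$. For small $\varepsilon>0$ we have $c/2+\varepsilon w\in\cC$, and hence $[z,c+\varepsilon w]\ge[z,c]/2$ for all $z\in A$. So $[z,c+\varepsilon w]<\Phi(c)$ is possible only for the finitely many $z$ with $[z,c]\le2\Phi(c)$, and it holds for none of them once $\varepsilon$ is small enough. Thus $\Phi(c+\varepsilon w)\ge\Phi(c)$, while $0<[x,c+\varepsilon w]<1$. Rescaling $c+\varepsilon w$ into $K$ contradicts maximality, and the claim follows.

The proper subspaces spanned by finite subsets of $A$ meet $\HH^d$ in a null set. For $x$ outside this set, $A(c)$ spans $\RR^n$, and so $x$ lies in a Delaunay cell.
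\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wedges}]
An interior point of $\pos F+\RR z$ has the form $w=p+tz$ with $p$ interior to $\pos F$. Then $z+\varepsilon w=\varepsilon p+(1+\varepsilon t)z$ is interior to $\pos F$ for small $\varepsilon>0$. A common interior point $w$ would therefore give a common interior point of $\pos F$ and $\pos F'$.
\end{proof}

\section{Coverings of hyperbolic space}\label{sec:hyp}

\subsection{From simplices to coverings}

Theorem~\ref{thm:hyp} rests on the following inequality, which is proved in Section~\ref{sec:onesimplex}.

\begin{proposition}\label{prop:hyp}
Let $F=\{z_0,\ldots,z_d\}\subset Z_r$ be linearly independent, and suppose that the sets $B(z_j)$ have a common point $c$. Then
\[
\sum_{i=0}^d\Vol W(F,z_i)\ge\vartheta_d(r)\Vol Q(F).
\]
Equality implies that $[z_j,z_k]=g_r$ for all $j\ne k$ and that $c=\frac1n\sum_jz_j$.
\end{proposition}

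\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
We may assume that $\vartheta(\eta)<\infty$. By Lemma~\ref{lem:P1}, Section~\ref{sec:laguerre} then applies to $A=\eta$ almost surely.

Let $c$ be a vertex. The set $A(c)$ lies in the affine hyperplane $\{z:[z,c]=\Phi(c)\}$. We triangulate its convex hull using only points of $A(c)$. By Lemma~\ref{lem:cells}(1), Proposition~\ref{prop:hyp} applies to the vertex set $F$ of each simplex. For fixed $z$, the sectors $W(F,z)$ are contained in $W(A(c),z)$, and by Lemma~\ref{lem:wedges} they overlap only in null sets. Summing over $F$ gives
\begin{equation}\label{eq:cell}
\sum_{z\in A(c)}\Vol W(A(c),z)\ge\vartheta_d(r)\Vol Q(A(c)).
\end{equation}

We now transport the volume of each sector uniformly onto its cell. Put
\[
f(x,y):=\sum_{c}\sum_{z\in A(c)}\frac{\one\{x\in W(A(c),z)\}\,\one\{y\in Q(A(c))\}}{\Vol Q(A(c))},
\]
where $c$ runs over the vertices. By Lemma~\ref{lem:cells}(2) and Lemma~\ref{lem:wedges}, the sectors that distinct cells cut from one ball overlap only in null sets. So for almost every $x$,
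\begin{equation}\label{eq:out}
\int f(x,y)\,\Vol(\dd y)\le\#\{z\in\eta:x\in B(z)\}.
\end{equation}
By \eqref{eq:cell} and Lemma~\ref{lem:cells}(3), for almost every $y$,
\begin{equation}\label{eq:in}
\int f(x,y)\,\Vol(\dd x)\ge\vartheta_d(r).
\end{equation}
By invariance and Fubini's theorem, \eqref{eq:out} holds almost surely at $x=o$, and \eqref{eq:in} holds almost surely at $y=o$. Applying \eqref{eq:mtp} to $m=\EE f$ gives $\vartheta(\eta)\ge\vartheta_d(r)$.

Suppose that equality holds. Then almost surely \eqref{eq:in} is an equality at every point of a fixed countable dense set, and so \eqref{eq:cell} is an equality for every cell. By Proposition~\ref{prop:hyp}, each simplex $F$ in the triangulation of $A(c)$ is congruent to $F_r$, and $c$ is interior to $\pos F$. Hence the triangulation has only one simplex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
The balls $B(z)$, $z\in F_r$, cover $Q(F_r)$. Indeed, let $x=\sum_jy_jz_j\in\HH^d$ with $y_j\ge0$, and let $c$ be the mean of $F_r$. Then $\sum_jy_j=[x,c]\ge1$ and $\sum_jy_j[z_j,x]=1$, so $[z_j,x]\le1$ for some $j$.

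In the two cases the dihedral angle of $Q(F_r)$ is $2\pi/6$ and $2\pi/5$, respectively. The images of $F_r$ under the symmetry group of the honeycomb give a periodic covering in which the sectors tile every ball. So \eqref{eq:out} and \eqref{eq:in} are equalities for these cells, and the density is $\vartheta_d(r)$. It remains to evaluate this number.

For (1), use the upper half-space model, with one vertex at $\infty$ and three on the unit circle. The center of the tetrahedron has height $\sqrt2$. Each sector therefore has volume $\frac{3\sqrt3}4\cdot\frac14$, and $\vartheta_3(\infty)=3\sqrt3/(4v_3)$.

For (2), there are $600$ simplices at each vertex, and each has volume $\pi^2/90$ by the Gauss--Bonnet formula. With $C=\cosh r$, the ball has volume $\frac{2\pi^2}3(C-1)^2(C+2)$. Hence $\vartheta_4(r)=\frac12(C-1)^2(C+2)=(30+4\sqrt5)/25$.
\end{proof}

\subsection{The inequality for one simplex}\label{sec:onesimplex}

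We split the proof of Proposition~\ref{prop:hyp} into four lemmata. Let $G=(G_{jk})_{0\le j,k\le d}$ be a symmetric matrix with diagonal entries $\kappa$ and positive off-diagonal entries. Define
\begin{align*}
D(G)&:=\int_{\RR_+^n}\exp\Bigl(-\frac12\sum_{j,k}G_{jk}y_jy_k\Bigr)\dd y,\\
N_i(G)&:=\int_{\RR_+^d}\exp\Bigl(-\frac12\sum_{j,k\ne i}(G_{ij}G_{ik}-\kappa G_{jk})y_jy_k\Bigr)\dd y.
\end{align*}
Let $\bar g$ and $\hat g$ be the arithmetic and geometric means of the off-diagonal entries of $G$. Let $G^{(g)}$ be the matrix with diagonal entries $\kappa$ and off-diagonal entries $g$. For a permutation $\pi$ of $\{0,\ldots,d\}$, put $G^\pi_{jk}:=G_{\pi(j)\pi(k)}$.

\begin{lemma}\label{lem:formulas}
Let $F=\{z_0,\ldots,z_d\}\subset Z_r$ be linearly independent, $G_{jk}=[z_j,z_k]$ and $\Delta=|\det(z_0,\ldots,z_d)|$. There are constants $a,b>0$, depending only on $d$ and $r$, such that
\[
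\Vol Q(F)=a\Delta D(G),\qquad\Vol W(F,z_i)=b\Delta N_i(G).
\]
\end{lemma}

The next two lemmata contain the main point. The first will also be used on the sphere, with $\kappa=1$.

\begin{lemma}\label{lem:concave}
For every $\kappa\ge0$ we have $D(G)\le D(G^{(\hat g)})$.
\end{lemma}

\begin{lemma}\label{lem:convex}
We have $\prod_{i=0}^dN_i(G)^{1/n}\ge N_0(G^{(\hat g)})$.
\end{lemma}

\begin{lemma}\label{lem:monotone}
The function $g\mapsto N_0(G^{(g)})/D(G^{(g)})$ is strictly decreasing on $(\kappa,\infty)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Let $G_{jk}=[z_j,z_k]$ and $s=\sum_jz_j$. By \eqref{eq:rcs} we have $G_{jk}>\kappa$ for $j\ne k$, and
\begin{equation}\label{eq:mean}
n\kappa+nd\,\bar g=[s,s]\le[s,c]^2\le n^2.
\end{equation}
Thus $\kappa<\hat g\le\bar g\le g_r$. The inequality of arithmetic and geometric means and the four lemmata give
\[
\frac{\sum_i\Vol W(F,z_i)}{\Vol Q(F)}
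=\frac ba\,\frac{\sum_iN_i(G)}{D(G)}
\ge\frac{nb}a\,\frac{N_0(G^{(\hat g)})}{D(G^{(\hat g)})}
\ge\frac{nb}a\,\frac{N_0(G^{(g_r)})}{D(G^{(g_r)})}=\vartheta_d(r).
\]
Equality forces $\hat g=\bar g=g_r$, so all off-diagonal entries equal $g_r$. Then \eqref{eq:mean} is an equality, and so $s=nc$.
\end{proof}

It remains to prove the lemmata.

\begin{proof}[Proof of Lemma~\ref{lem:formulas}]
The first formula is \eqref{eq:polar} after the substitution $x=\sum_jy_jz_j$.

For the second we may take $i=0$. Write $x=y_0z_0+w$, where $w=\sum_{j\ge1}y_jz_j$, $y_0\in\RR$ and $y=(y_1,\ldots,y_d)\in\RR_+^d\setminus\{0\}$. By \eqref{eq:rcs},
\[
P(y):=[z_0,w]^2-\kappa[w,w]>0.
\]
This is the quadratic form in the definition of $N_0$. Put $p:=[z_0,x]=\kappa y_0+[z_0,w]$ and $t^2:=[x,x]$. Expanding gives
\[
p^2=P(y)+\kappa t^2,\qquad t\,\dd t=p\,\dd y_0.
\]
Fix $y$. The values of $y_0$ for which $x$ is future timelike correspond bijectively to the values $t\in(0,\infty)$. Moreover, $x/t\in B(z_0)$ means $p\le t$, that is, $t^2\ge P(y)/(1-\kappa)$. So \eqref{eq:polar} gives
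\[
\Vol W(F,z_0)=a\Delta\int_{\RR_+^d}H(P(y))\,\dd y,\qquad
H(q):=\int_{\sqrt{q/(1-\kappa)}}^\infty\frac{te^{-t^2/2}}{\sqrt{q+\kappa t^2}}\,\dd t.
\]
Since $P$ is positive and homogeneous of degree two, every measurable $\psi\ge0$ satisfies
\[
\int_{\RR_+^d}\psi(P(y))\,\dd y=\bigl|\{y\in\RR^d_+:P(y)\le1\}\bigr|\cdot d\int_0^\infty\psi(\rho^2)\rho^{d-1}\,\dd\rho.
\]
The last integral is finite for $\psi=H$, because $H(q)\le q^{-1/2}e^{-q/2}$ and $d\ge2$. Comparing $\psi=H$ with $\psi(q)=e^{-q/2}$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:concave}]
The integral $D(G)$ is finite. This is clear for $\kappa>0$. For $\kappa=0$ it follows by comparison with a regular ideal simplex, since $D$ is decreasing in each entry.

Write $G_{jk}=e^{x_{jk}}$ for $j<k$, and substitute $y_j=e^{t_j}$. Then
\[
D(G)=\int_{\RR^n}\exp\Bigl(\sum_jt_j-\frac\kappa2\sum_je^{2t_j}-\sum_{j<k}e^{x_{jk}+t_j+t_k}\Bigr)\dd t.
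\]
The exponent is jointly concave in $(x,t)$. By Pr\'ekopa's theorem, $\log D$ is concave in $x=(x_{jk})$. We have $D(G^\pi)=D(G)$ for all $\pi$. The average of the vectors $x$ belonging to the matrices $G^\pi$ has all coordinates equal to $\log\hat g$. The lemma follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
Replacing $y_j$ by $y_j/G_{0j}$ gives $N_0(G)=\int_{\RR_+^d}f_G$, where
\begin{equation}\label{eq:gauge}
f_G(y):=\prod_{j=1}^d\frac1{G_{0j}}\cdot\exp\Bigl(-\frac12\Bigl(\sum_{j=1}^dy_j\Bigr)^2+\frac\kappa2\sum_{j,k=1}^d\frac{G_{jk}}{G_{0j}G_{0k}}\,y_jy_k\Bigr).
\end{equation}
Consider the matrices $G^\pi$. The geometric mean over $\pi$ of the prefactors is $\hat g^{-d}$. By the inequality of arithmetic and geometric means, the average over $\pi$ of $G^\pi_{jk}/(G^\pi_{0j}G^\pi_{0k})$ is at least $1/\hat g$ for $j\ne k$, and at least $\kappa/\hat g^2$ for $j=k$. These are the values for $G^{(\hat g)}$. Hence $\prod_\pi f_{G^\pi}^{1/n!}\ge f_{G^{(\hat g)}}$ on $\RR_+^d$. Since $N_0(G^\pi)=N_{\pi(0)}(G)$, H\"older's inequality yields
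\[
\prod_iN_i(G)^{1/n}=\prod_\pi\Bigl(\int f_{G^\pi}\Bigr)^{1/n!}\ge\int\prod_\pi f_{G^\pi}^{1/n!}\ge N_0(G^{(\hat g)}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:monotone}]
For $g>\kappa$ both integrals are finite and positive. For $y\in\RR_+^d$ put
\[
S:=\sum_{j=1}^dy_j,\qquad q_g(y):=\frac1g\sum_{j\ne k}y_jy_k+\frac\kappa{g^2}\sum_jy_j^2.
\]
Replacing $y_j$ by $y_j/g$ for $j\ge1$ gives
\begin{align*}
g^dN_0(G^{(g)})&=\int_{\RR_+^d}e^{-S^2/2+\kappa q_g(y)/2}\,\dd y,\\
g^dD(G^{(g)})&=\int_{\RR_+^d}\int_0^\infty e^{-\kappa y_0^2/2-y_0S-q_g(y)/2}\,\dd y_0\,\dd y.
\end{align*}
For almost every $y$, the function $g\mapsto q_g(y)$ is strictly decreasing. So the first expression is nonincreasing in $g$, and the second is strictly increasing.
\end{proof}

\section{Coverings of the sphere}\label{sec:sph}

\subsection{From simplices to coverings}

The spherical counterpart of Proposition~\ref{prop:hyp} is the following.

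\begin{proposition}\label{prop:sph}
Let $0<r\le\pi/6$ or $r=r_d^\times$. Let $T$ be a spherical simplex with linearly independent vertices $v_0,\ldots,v_d$, contained in a cap of radius $r$ with center $c$. Then
\[
\sum_{i=0}^d\alpha(T,v_i)\ge\nu_d(r)\,\sigma(T).
\]
Equality implies that $T$ is congruent to $T_r$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sph}]
Let $P$ be the convex hull of the centers. Since the caps cover, the support function of $P$ is at least $\cos r>0$ on $\SPH^d$. So the origin is interior to $P$, and the vertices of a facet with outer unit normal $c$ lie in the cap of radius $r$ about $c$.

Triangulate each facet using only its vertices, and project radially. The resulting simplices $T$ tile $\SPH^d$. By Lemma~\ref{lem:wedges}, their angles at any one center sum to at most $1$. Hence
\[
N\ge\sum_T\sum_v\alpha(T,v)\ge\nu_d(r)\sum_T\sigma(T)=\nu_d(r).
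\]
If equality holds, then the centers are distinct and each $T$ is congruent to $T_r$. The only cap of radius $r$ that contains $T_r$ is the concentric one. So the normal $c$ of a facet is interior to every simplex $T$ of that facet, and there is only one such simplex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sph}]
Let $r$ be the radius in the statement. In (1), $T_r$ is an orthant, so $\nu_d(r)=n2^{-d}/2^{-n}=2d+2$. In (2), $r<\pi/6$ and $T_r$ is a cell of the $600$-cell, with $20$ cells at each vertex. So $\nu_3(r)=\frac4{20}\cdot600=120$.

Suppose that $\nu_d(r)$ points have covering radius at most $r$. Then equality holds in Theorem~\ref{thm:sph}, and all facets of their convex hull are congruent regular simplices inscribed in $\SPH^d$. Adjacent facets are mirror images in the linear span of their common ridge. Hence the polytope is determined by one facet, and it is congruent to the regular polytope in question. The covering radius of the vertices of that polytope is exactly $r$.
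\end{proof}

To prove Proposition~\ref{prop:sph}, let $G_{jk}:=\langle v_j,v_k\rangle$ and $\Delta:=\sqrt{\det G}$. Write a standard Gaussian vector of $\RR^n$ as $\sum_jY_jv_j$. Then $Y$ has density $(2\pi)^{-n/2}\Delta e^{-y^{\mathsf T}Gy/2}$, and
\begin{equation}\label{eq:gauss}
\sigma(T)=\mathbb P(Y_j\ge0\text{ for all }j),\qquad
\alpha(T,v_i)=\mathbb P(Y_j\ge0\text{ for all }j\ne i).
\end{equation}
Since $\langle v_j,c\rangle\ge\cos r$ for all $j$, we have
\begin{equation}\label{eq:cap}
y^{\mathsf T}Gy=\Bigl|\sum_jy_jv_j\Bigr|^2\ge\cos^2r\,\Bigl(\sum_jy_j\Bigr)^2,\qquad y\in\RR_+^n.
\end{equation}

\subsection{Caps of radius at most $\pi/6$}

In this case the edges of $T$ have length at most $\pi/3$, so $s_{jk}:=1-G_{jk}\in(0,\frac12]$ for $j\ne k$. We use the notation $D$, $G^{(g)}$, $\bar g$, $\hat g$ of Section~\ref{sec:onesimplex} with $\kappa=1$. Let $\bar s=1-\bar g$ and $\hat s$ be the arithmetic and geometric means of the $s_{jk}$. Integrating out $y_i$ in \eqref{eq:gauss} gives
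\[
\sigma(T)=(2\pi)^{-n/2}\Delta D(G),\qquad\alpha(T,v_i)=(2\pi)^{-d/2}\Delta M_i(G),
\]
where
\[
M_i(G):=\int_{\RR_+^d}\exp\Bigl(-\frac12\sum_{j,k\ne i}(G_{jk}-G_{ij}G_{ik})y_jy_k\Bigr)\dd y.
\]
The sign change in the exponent destroys the proof of Lemma~\ref{lem:convex}. We compare instead with the arithmetic mean, and show that the gain in the angles pays for the loss in the volume.

\begin{lemma}\label{lem:gain}
We have $\prod_iM_i(G)^{1/n}\ge(\bar s/\hat s)^{d/2}M_0(G^{(\bar g)})$.
\end{lemma}

\begin{lemma}\label{lem:loss}
We have $D(G)\le(\bar g/\hat g)^{d/2}D(G^{(\bar g)})$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:sph} for $r\le\pi/6$]
The function $\log(s/(1-s))$ is strictly concave on $(0,\frac12]$. This gives Ky Fan's inequality $\hat s/\hat g\le\bar s/\bar g$, with equality only if all $s_{jk}$ agree. By Lemmata~\ref{lem:gain} and~\ref{lem:loss},
\[
\frac{\sum_iM_i(G)}{D(G)}\ge n\,\frac{M_0(G^{(1-\bar s)})}{D(G^{(1-\bar s)})}.
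\]
For $G^{(1-s)}$, the quadratic form in $M_0$ is $s(1-s)(\sum_jy_j)^2+s|y|^2$, which is increasing in $s\in(0,\frac12]$. The quadratic form in $D$ is decreasing in $s$. So the right-hand side is strictly decreasing in $\bar s\in(0,\frac12]$.

Finally, \eqref{eq:cap} with $y=(1,\ldots,1)$ gives $\bar s\le\frac nd\sin^2r$. The number $\frac nd\sin^2r$ is less than $\frac12$, and it is the common value of the $s_{jk}$ for $T_r$. This proves the inequality. Equality requires that all $s_{jk}$ take this value.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
Replacing $y_j$ by $y_j/\sqrt{s_{0j}}$ gives
\[
M_0(G)=\prod_{j=1}^ds_{0j}^{-1/2}\int_{\RR_+^d}e^{-y^{\mathsf T}Ly/2}\,\dd y,
\]
where
\[
L_{jj}=2-s_{0j},\qquad L_{jk}=2\cos\theta_{jk}-\sqrt{s_{0j}s_{0k}}\quad(j\ne k).
\]
Here $\theta_{jk}$ is the angle at $v_0$ of the Euclidean triangle $v_0v_jv_k$, whose sides are proportional to $\sqrt{s_{0j}}$, $\sqrt{s_{0k}}$, $\sqrt{s_{jk}}$. For $G^{(\bar g)}$ the entries of $L$ are $2-\bar s$ and $1-\bar s$, and the prefactor is $\bar s^{-d/2}$.

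Apply H\"older's inequality to the permuted matrices $G^\pi$, as in Lemma~\ref{lem:convex}. The geometric mean of the prefactors is $\hat s^{-d/2}$, and the average of $L_{jj}$ is $2-\bar s$. It remains to show that the average of $L_{jk}$ is at most $1-\bar s$ for $j\ne k$.

We group the terms by triangles. It then suffices to show that a Euclidean triangle with sides $1\ge a\ge b\ge c>0$ and angles $\theta_1,\theta_2,\theta_3$ satisfies
\begin{equation}\label{eq:triangle}
3-2\sum_l\cos\theta_l\ge E:=a^2+b^2+c^2-ab-bc-ca.
\end{equation}
By the law of cosines,
\begin{align*}
abc\Bigl(3-2\sum_l\cos\theta_l\Bigr)&=a(a-b)(a-c)+b(b-a)(b-c)+c(c-a)(c-b)\\
&=cE+(a-b)\bigl((a-c)^2-(b-c)^2\bigr)\ge cE.
\end{align*}
Since $E\ge0$ and $ab\le1$, this proves \eqref{eq:triangle}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loss}]
By Lemma~\ref{lem:concave}, $D(G)\le D(G^{(\hat g)})$. Integrating along rays shows that $D(G^{(g)})$ is a constant multiple of
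\[
\int_\Sigma\bigl(g+(1-g)|y|^2\bigr)^{-n/2}\,\dd y,\qquad\Sigma:=\Bigl\{y\in\RR_+^n:\sum_jy_j=1\Bigr\}.
\]
On $\Sigma$ we have $|y|^2\ge1/n$. Since $\hat g\le\bar g\le1$, it follows that
\[
\frac{\bar g+(1-\bar g)|y|^2}{\hat g+(1-\hat g)|y|^2}\le\frac{1+d\bar g}{1+d\hat g}\le\Bigl(\frac{\bar g}{\hat g}\Bigr)^{d/n}.
\]
The first inequality holds because the quotient is nonincreasing in $|y|^2$. The second holds because the derivative of $\log(1+dg)$ with respect to $\log g$ is at most $d/n$ for $g\le1$. Raising to the power $n/2$ gives the claim.
\end{proof}

\subsection{The cross-polytope}

For $r=r_d^\times$ the entries of $G$ may be negative, so logarithmic coordinates are not available. We use instead that the extremal simplex is an orthant, for which the coordinates $Y_j$ are independent.

Let $\EE_+$ denote expectation conditional on $Y\in\RR_+^n$, and put
\[
R_i:=\frac{\alpha(T,v_i)}{\sigma(T)},\qquad u_i:=\EE_+Y_i,\qquad w_i:=(Gu)_i,\qquad\gamma:=h(0)=\sqrt{2/\pi}.
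\]
The following estimate for a single coordinate does not use \eqref{eq:cap}.

\begin{lemma}\label{lem:coordinate}
For every $i$,
\[
R_i\ge2+2\,(u_iw_i-2\gamma u_i+\gamma^2).
\]
Equality implies that $G_{ij}=0$ for all $j\ne i$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:sph} for $r=r_d^\times$]
We have $\cos^2r=1/n$ and $\nu_d(r)=2n$. Applying \eqref{eq:cap} to the vector $u\in\RR_+^n$ gives
\[
\sum_iu_iw_i=u^{\mathsf T}Gu\ge\frac1n\Bigl(\sum_iu_i\Bigr)^2\ge2\gamma\sum_iu_i-n\gamma^2.
\]
Summing Lemma~\ref{lem:coordinate} over $i$ therefore yields $\sum_iR_i\ge2n$. Equality implies that $G$ is the identity matrix.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coordinate}]
We drop the index $i$ from $R$, $u$ and $w$, and put $m:=\sum_{j\ne i}G_{ij}Y_j$. Given the other coordinates, $Y_i$ is normal with mean $-m$ and variance $1$. It is nonnegative with probability $\Psi(m)$. Conditioned on this event, it has mean $h(m)-m$, and its density at $0$ is $h(m)$. By \eqref{eq:gauss},
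\begin{equation}\label{eq:conditional}
R=\EE_+\frac1{\Psi(m)},\qquad w=u+\EE_+m=\EE_+h(m).
\end{equation}
Define $t\in\RR$ by $h(t)=w$. We need three estimates.

First, $h$ is convex and increasing, so $h(\EE_+m)\le h(t)$ and $\EE_+m\le t$. Hence
\begin{equation}\label{eq:ulower}
u\ge h(t)-t.
\end{equation}

Second, the derivative of $1/\Psi$ with respect to $h$ at a point $x$ is $1/\bigl(\Psi(x)(h(x)-x)\bigr)$. This is strictly increasing by \eqref{eq:sampford}. So $1/\Psi$ is a strictly convex function of $h$. It is also strictly convex in $x$, with derivative $2\gamma$ at $0$. Jensen's inequality and \eqref{eq:conditional} give
\begin{equation}\label{eq:Rlower}
R\ge\frac1{\Psi(t)}\ge2+2\gamma t.
\end{equation}

Third, by Pr\'ekopa's theorem the density of $Y_i$ under $\EE_+$ is log-concave on $[0,\infty)$. Its value at $0$ is $\EE_+h(m)=w$. A log-concave density has nondecreasing hazard rate, so its tail at $x\geq0$ is at most $e^{-wx}$. Thus
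\begin{equation}\label{eq:uupper}
uw\le1.
\end{equation}

Suppose that $w\le2\gamma$. By \eqref{eq:ulower},
\begin{align*}
u(w-2\gamma)+\gamma^2&\le(h(t)-t)(h(t)-2\gamma)+\gamma^2\\
&=(h(t)-t-\gamma)(h(t)-\gamma)+\gamma t\le\gamma t.
\end{align*}
The last step holds because $h(t)-t$ is decreasing, $h(t)$ is increasing, and both equal $\gamma$ at $t=0$. Together with \eqref{eq:Rlower}, this proves the inequality. In the case of equality, both inequalities in \eqref{eq:Rlower} are equalities, so $t=0$ and $m=0$ almost surely on $\{Y\in\RR_+^n\}$. This means that $G_{ij}=0$ for all $j\ne i$.

Suppose now that $w>2\gamma=1.595\ldots$ Since $h(1)=1.525\ldots$, we have $t>1$, and so $R>1/\Psi(1)>6$ by \eqref{eq:Rlower}. By \eqref{eq:uupper},
\[
2+2(uw-2\gamma u+\gamma^2)\le4+2\gamma^2<6.
\]
So in this case the inequality is strict.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ball} K.~Ball, Logarithmically concave functions and sections of convex sets in $\RR^n$, \emph{Studia Math.} 88 (1988), 69--84.

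\bibitem{BS} I.~Benjamini and O.~Schramm, Percolation in the hyperbolic plane, \emph{J. Amer. Math. Soc.} 14 (2001), 487--507.

\bibitem{Boro} S.~Borodachov, Optimal antipodal configuration of $2d$ points on a sphere in $\RR^d$ for covering, preprint, 2022.

\bibitem{Bor78} K.~B\"or\"oczky, Packing of spheres in spaces of constant curvature, \emph{Acta Math. Acad. Sci. Hungar.} 32 (1978), 243--261.

\bibitem{Bor04} K.~B\"or\"oczky Jr., \emph{Finite Packing and Covering}, Cambridge University Press, 2004.

\bibitem{BW} K.~B\"or\"oczky Jr.\ and G.~Wintsche, Covering the sphere by equal spherical balls, in \emph{Discrete and Computational Geometry: The Goodman--Pollack Festschrift}, Springer, 2003, 235--251.

\bibitem{BR} L.~Bowen and C.~Radin, Densest packing of equal spheres in hyperbolic space, \emph{Discrete Comput. Geom.} 29 (2003), 23--39.

\bibitem{Cox54} H.~S.~M.~Coxeter, Arrangements of equal spheres in non-Euclidean spaces, \emph{Acta Math. Acad. Sci. Hungar.} 5 (1954), 263--274.

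\bibitem{CFR} H.~S.~M.~Coxeter, L.~Few and C.~A.~Rogers, Covering space with equal spheres, \emph{Mathematika} 6 (1959), 147--157.

\bibitem{DLMZ} L.~Dalla, D.~G.~Larman, P.~Mani-Levitska and C.~Zong, The blocking numbers of convex bodies, \emph{Discrete Comput. Geom.} 24 (2000), 267--277.

\bibitem{EP} D.~B.~A.~Epstein and R.~C.~Penner, Euclidean decompositions of noncompact hyperbolic manifolds, \emph{J. Differential Geom.} 27 (1988), 67--80.

\bibitem{FT59} L.~Fejes T\'oth, Kugelunterdeckungen und Kugel\"uberdeckungen in R\"aumen konstanter Kr\"ummung, \emph{Arch. Math.} 10 (1959), 307--313.

\bibitem{FT64} L.~Fejes T\'oth, \emph{Regular Figures}, Pergamon Press, 1964.

\bibitem{FFK} L.~Fejes T\'oth, G.~Fejes T\'oth and W.~Kuperberg, \emph{Lagerungen: Arrangements in the Plane, on the Sphere, and in Space}, Springer, 2023.

\bibitem{GS} A.~Gusakova and P.~Spanos, Random Laguerre tessellations in hyperbolic space, arXiv:2611.14063, 2026.

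\bibitem{Pre} A.~Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.

\bibitem{Rog58} C.~A.~Rogers, The packing of equal spheres, \emph{Proc. London Math. Soc.} (3) 8 (1958), 609--620.

\bibitem{Sam} M.~R.~Sampford, Some inequalities on Mill's ratio and related functions, \emph{Ann. Math. Statist.} 24 (1953), 130--132.

\end{thebibliography}

\end{document}
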